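\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\newcommand{\tei}{Teichm\"uller}
\newcommand{\qc}{quasiconformal}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\SV}{\operatorname{SV}}
\newcommand{\EL}{\operatorname{EL}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Entire functions with escaping singular orbits]{Infinite-dimensional Thurston theory for entire functions of finite type:\\ singular orbits escaping on rays and endpoints}
\author{Claude}
\date{Autonomous unpublished manuscript}

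\begin{document}

\begin{abstract}
We prove a Thurston-type theorem for transcendental entire functions with finitely many singular values, all of which escape on dynamic rays or their endpoints: every quasiregular model with this behavior is Thurston equivalent to an entire function, unique up to affine conjugation. Nothing is assumed about the growth of the function, the area of its tracts, the speed of escape, or the distances between singular orbits. For functions of finite order the theorem covers \emph{all} escaping singular orbits.

The main step is an a priori bound for the Thurston iteration. It comes from an extremal length estimate: after enough pull-backs, a conformal structure of large dilatation $K$ distorts a neighborhood of an arc of a ray by only a small fraction of $K$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A transcendental entire function $f_0$ is of \emph{finite type} if its set $\SV(f_0)$ of finite singular values is finite. Its \emph{parameter space} consists of the entire functions obtained from $f_0$ by pre- and post-composition with \qc\ homeomorphisms. The part of this space where all singular values escape to $\infty$ is the analogue of the shift locus of polynomials. One would like to know which escaping behavior occurs there, and whether it determines the function. Following Bogdanov \cite{Bo2,Bo5}, we prescribe the behavior by a quasiregular map.

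\begin{defn}[Models, Thurston equivalence]
A \emph{model} is a map $f=c\circ f_0$, where $f_0$ is a transcendental entire function of finite type and the \emph{capture} $c$ is a \qc\ homeomorphism of $\C$ equal to the identity near $\infty$. We put $\SV(f)=c(\SV(f_0))$ and $P_f=\bigcup_{n\geq0}f^n(\SV(f))$.

The model is \emph{Thurston equivalent} to an entire function $g$ if $\varphi\circ f=g\circ\psi$ for \qc\ homeomorphisms $\varphi,\psi$ of $\C$ that are isotopic relative to $P_f$.
\end{defn}

For example, let $\SV(f_0)=\{v_1,\dots,v_m\}$, and let $a_1,\dots,a_m$ be distinct escaping points of $f_0$ whose strict forward orbits contain none of the $a_i,v_i$. If $c$ maps $v_i$ to $a_i$ and fixes these forward orbits, then the singular orbits of $f$ are the chosen orbits of $f_0$.

\begin{defn}[Escape on ray tails]
A \emph{ray tail} of $f$ is a curve $\mathcal R:[0,\infty)\to\C$ such that each $f^n\circ\mathcal R$, $n\geq0$, is injective and tends to $\infty$, and $f^n\circ\mathcal R\to\infty$ uniformly as $n\to\infty$. A point \emph{escapes on ray tails} if one of its iterates lies on a ray tail.
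\end{defn}

The point $\mathcal R(0)$ may be the endpoint of a dynamic ray, and such points can escape arbitrarily slowly.

For exponential maps, escaping parameters were classified completely by F\"orster, Rempe and Schleicher \cite{FRS}. An approach through an infinite-dimensional Thurston iteration goes back to \cite{Fo,Bo1}. Bogdanov applied it to
$$\mathcal N_d=\{p\circ\exp: p\text{ a monic polynomial of degree }d\}.$$
In \cite[Theorem~1.4]{Bo2} he realized prescribed external addresses and potentials under four restrictions: there are finitely many non-trivial clusters, no address is (pre-)periodic, the addresses do not overlap, and no singular value is an endpoint. The first two restrictions were removed in \cite{Bo3,Bo4}.

The most general results we know are in \cite{Bo5}. There a model is shown to be Thurston equivalent to an entire function if $f_0$ has finite order and a power-law version of the asymptotic area property, the singular orbits eventually satisfy $\log|f^{n+1}(v)|>k|f^n(v)|$ for some $k>0$, and the points of $\log P_f$ are uniformly separated. That paper also has versions in which a stronger area condition pays for slower escape or faster growth. We need no condition of any of these kinds.

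\begin{thm}[Classification Theorem]\label{thm:main}
Let $f$ be a model all of whose singular values escape on ray tails. Then $f$ is Thurston equivalent to an entire function, which is unique up to affine conjugation.

More precisely, Thurston's pull-back map $\sigma$ has exactly one fixed point in the \tei\ space of $\C\setminus P_f$. Every $\sigma$-orbit is bounded, and for every finite $E\subset P_f$ it converges to the fixed point in the \tei\ space of $\C\setminus E$.
\end{thm}

Conversely, an entire function of finite type whose singular values escape on ray tails is its own model. So these functions are classified by the Thurston classes of such models.

Suppose that $f_0$ is a finite composition of functions of finite order with bounded singular sets. Then every escaping point of $f_0$ escapes on ray tails \cite[Theorem~1.2 and Section~4]{RRRS}. Since $f=f_0$ wherever $|f|$ is large, the same is true of $f$.

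\begin{cor}[Finite order]\label{cor:order}
Let $f_0$ be of finite type and finite order, or a finite composition of such functions. Then every model $c\circ f_0$ whose singular values escape is Thurston equivalent to an entire function, unique up to affine conjugation.
\end{cor}

In $\mathcal N_d$ the conclusion can be expressed in the coordinates of \cite{Bo2}. Recall that a ray tail has external address $(s_0s_1\dots)$ if its $n$-th image is asymptotic to $\mathbb R_++2\pi is_n/d$.

\begin{cor}[Addresses and speeds]\label{cor:Nd}
Let $f_0\in\mathcal N_d$, and let $f=c\circ f_0$ be a model whose singular values escape. The equivalence $\varphi\circ f=g\circ\psi$ can be chosen so that $g\in\mathcal N_d$ and
$$g^n(\varphi(a))-f^n(a)\to0\qquad\text{for all }a\in P_f.$$
If $a$ lies on a ray tail of $f$, then $\varphi(a)$ lies on a ray tail of $g$ with the same external address.
\end{cor}

Applied to the captures of \cite{Bo2}, this gives the existence statements of \cite{Bo2,Bo3,Bo4}. It also allows endpoints, overlapping addresses and singular orbits that merge.

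\begin{remark}
Uniqueness refers to a fixed model, capture included. Addresses and potentials alone need not determine the function, so the uniqueness assertions of \cite{Bo2,Bo3,Bo4} should be read with the same proviso. Indeed, $g(z)=(e^z+b)^2+v$ has singular values $v$ and $v+b^2$. For $|b|,|v|\leq T^2$ and $\Re z\geq T/2$ we have $g(z)=e^{2z}(1+o(1))$ uniformly as $T\to\infty$. Hence the points of potentials $T$ and $2T$ on two given rays depend continuously on $(b,v)$ and equal $T+\pi is_0+o(1)$ and $2T+\pi is_0'+o(1)$. By Brouwer's theorem they are the singular values for some $b\approx\sqrt T$, and also for some $b\approx-\sqrt T$.
\end{remark}

\begin{remark}
Some functions of finite type and infinite order have escaping points that do not escape on ray tails \cite{Bi}. We do not know whether Theorem~\ref{thm:main} holds for singular orbits of this kind. The infinite-order results of \cite{Bo5} do not presuppose rays, and to this extent they are not contained in ours. Realization theorems for bounded post-singular sets can be found in \cite{HSS,vS,DD}; we do not use them.
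\end{remark}

The proofs in \cite{Bo2,Bo5} construct an invariant compact set of maps that are close to the identity near $\infty$. Without an area condition the pull-back need not preserve such closeness, and we proceed as follows.
\begin{enumerate}
\item We add marked points along the rays, so that each marked point is joined to $\infty$ by a chain of compact arcs.
\item We show that after many pull-backs of a structure of dilatation $K$, the curve around such an arc has extremal length at most $\epsilon K$.
\item We deduce that the Thurston iteration stays at bounded distance from a set of markings of small displacement. A holomorphic motion, modeled on Rempe's conjugacy near $\infty$ \cite{Re}, then shows that the iteration is bounded.
\item We prove contraction along bounded orbits. This uses the loss of mass of quadratic differentials under push-forward, as in \cite{DH,HSS}, and an estimate of their residues.
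\end{enumerate}

\subsubsection*{Structure of the article}
Section~\ref{sec:setup} fixes the notation. Section~\ref{sec:spiders} contains step (1) and introduces the markings of small displacement. Steps (2) and (3) are carried out in Section~\ref{sec:bounds}. Section~\ref{sec:contraction} contains step (4) and the proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:Nd}. Four non-dynamical lemmas about curves are proved in Appendix~\ref{sec:app}.

\section{Setup of the Thurston iteration}\label{sec:setup}

From now on $f$ is as in Theorem~\ref{thm:main}. The set $P=P_f$ is infinite, closed and discrete. After conjugating $f$ by $c$ and by an affine map, we may assume that
$$f=f_0\circ c,\qquad 0,1\in P.$$
A homeomorphism is \emph{normalized} if it fixes $0$ and $1$. We write $D_r=\{|z|<r\}$.

\subsection{\tei\ spaces}
Conformal structures $\nu$ on $\C$ are measurable and have finite maximal dilatation $K(\nu)$. For a closed discrete set $Q$, the \tei\ space $\T(Q)$ consists of the \qc\ homeomorphisms of $\C$, up to affine post-composition and isotopy relative to $Q$. We write $\simeq$ for isotopy. A point is denoted by $[\varphi]$, or by $[\nu]$ if $\nu$ is the pull-back of the standard structure by $\varphi$.

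Let $K_Q([\varphi],[\psi])$ be the least dilatation of a map isotopic to $\psi\circ\varphi^{-1}$ relative to $\varphi(Q)$. For $E\subset Q$, we compute $K_E$ after forgetting the other marked points. If $\SV(f)\cup f(Q)\subset Q$, then
$$\sigma[\nu]=[f^*\nu]$$
defines a self-map of $\T(Q)$ that does not increase $K_Q$. Its fixed points in $\T(P)$ are the classes of Thurston equivalences with entire functions.

For a closed curve $\alpha\subset\C\setminus Q$, not necessarily simple, $\EL_\tau(\alpha)$ is the extremal length of its free homotopy class at $\tau\in\T(Q)$. It does not increase when marked points are forgotten. Geometric intersection numbers are denoted by $i(\cdot,\cdot)$. We use three standard facts.

\smallskip
(T1) $K_Q=\sup K_E$, the supremum being over finite $E\subset Q$. Indeed, extremal maps for an exhaustion of $Q$ have a limit, which is in the right class relative to each finite set. A homeomorphism isotopic to the identity relative to each finite subset of $Q$ induces an inner automorphism of the free group $\pi_1(\C\setminus Q)$, and so it is isotopic to the identity relative to $Q$ \cite{Ep}.

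\smallskip
(T2) For finite $E$ we have $K_E(\tau,\tau')=\sup_\gamma\EL_\tau(\gamma)/\EL_{\tau'}(\gamma)$, where $\gamma$ runs over the essential (non-trivial, non-peripheral) simple closed curves in $\C\setminus E$ \cite{Ke}.

\smallskip
(T3) For such $\gamma$ and $\tau$ there is a Jenkins--Strebel differential $q$ of area $1$, whose closed trajectories are homotopic to $\gamma$ and fill a cylinder of height $w=\EL_\tau(\gamma)^{-1/2}$ \cite{St}. In the metric $|q|^{1/2}$, every curve homotopic to $\gamma$ has length at least $1/w$, and every closed curve $\beta$ has length at least $w\,i(\gamma,\beta)$. If $\beta$ avoids the zeros and is transverse to the trajectories, its transverse measure equals $w\,i(\gamma,\beta)$. In particular we have Minsky's inequality \cite{Mi}
$$i(\gamma,\beta)^2\leq\EL_\tau(\gamma)\EL_\tau(\beta).$$

\subsection{Expansion near $\infty$}
Unless stated otherwise, lengths and distances in the plane refer to the complete metric
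$$\rho(z)|dz|=\frac{|dz|}{(e+|z|)\log(e+|z|)}.$$
In logarithmic coordinates we use $\tilde\rho=\exp^*\rho$. It satisfies $\tilde\rho(\zeta)\leq1/\Re\zeta$ for $\Re\zeta>0$.

Choose $r_0\geq e$ so that $D_{r_0}$ contains $\SV(f)$, $\supp c$, $f(\supp c)$, $f(0)$ and $f(1)$, and put $W=\C\setminus\overline{D}_{r_0}$. The components of $f^{-1}(W)$ are the \emph{tracts}. Each tract $T$ is simply connected and omits $0$, and $f:T\to W$ is a holomorphic universal covering. So every branch of $\log\circ f\circ\exp$ maps a component of $\exp^{-1}(T)$ conformally onto $\{\Re\zeta>\log r_0\}$. The inverses of these maps are the \emph{logarithmic inverse branches}.

By \cite[Lemma~1]{EL} we have $|zf'(z)/f(z)|\geq\frac1{4\pi}\log(|f(z)|/r_0)$ on the tracts. Therefore
\begin{equation}\label{eqn:expansion}
|f'(z)|\frac{\rho(f(z))}{\rho(z)}\geq\frac{\log(e+|z|)}{32\pi}\qquad\text{whenever }|f(z)|\geq r_0^2.
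\end{equation}
Fix $r_1\geq r_0^2$ so that the right-hand side is at least $4$ for $|z|\geq r_1$, and put $D^*=D_{r_1+1}$. A point is \emph{far} if its distance from $D^*$ is at least $3$.

If $\varphi$ is a normalized \qc\ map with Beltrami coefficient $\mu$, we denote by $\varphi^\lambda$ the normalized map with coefficient $\lambda\mu$. It depends holomorphically on $\lambda$. By the variational formula \cite[Chapter~V]{Ah}, the vector field $v_t$ generating the isotopy $\varphi^t$, $t\in[0,1]$, satisfies
\begin{equation}\label{eqn:field}
\|\bar\partial v_t\|_\infty+\sup\rho|v_t|\leq\frac{C\|\mu\|_\infty}{1-\|\mu\|_\infty^2}
\end{equation}
with an absolute constant $C$.

\section{Spiders and small flows}\label{sec:spiders}

\subsection{The spider}
Choose $j\geq1$ so that, for each singular value $v$, the point $f^j(v)$ is the initial point of a ray tail which, together with all its forward images, consists of far points. These ray tails and their forward images will be called the \emph{tails}. Every disk meets only finitely many of them. Put $G=f^j$. It is a covering over the complement of the finite set $S=\bigcup_{n<j}f^n(\SV(f))\subset P$.

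Let $Q_0$ be the union of the forward orbits of the following points:
\begin{itemize}
\item the points of $P$ lying on tails;
\item a sequence tending to $\infty$ on each of the finitely many initial tails;
\item finitely many points on tails, not in $S$, chosen so that any two points of $S$ on a common tail are separated on it by one of them.
\end{itemize}
Then $Q_0$ is closed, discrete, forward invariant, and unbounded along each tail. For the rest of the article we put
$$Q=G^{-1}(Q_0).$$
This set is also closed, discrete and forward invariant, and it contains $P\cup Q_0$.

An \emph{edge} is an arc of a tail between two consecutive points of $Q_0$. For each edge $\ell$ fix a bounded Jordan domain $V_\ell\supset\ell$ whose closure meets $P\cup Q_0$ only in the two endpoints of $\ell$. At most one of these endpoints is in $S$.

\begin{lmm}[Spider]\label{lmm:spider}
There is a locally finite family $\mathcal S$ of arcs, called \emph{segments}, such that:
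\begin{enumerate}
\item each segment joins two distinct points of $Q$, meets $Q$ nowhere else, and is mapped by $G$ into some $V_\ell$;
\item each point of $Q$ is joined by chains of segments to points of $Q$ of arbitrarily large modulus.
\end{enumerate}
\end{lmm}
\begin{proof}
Let $U$ be a component of $G^{-1}(V_\ell)$. Either $G:U\to V_\ell$ is proper, or it is a universal covering of $V_\ell\setminus\{b'\}$, where $b'\in S$ is an endpoint of $\ell$. In the first case the segments in $U$ are the lifts of $\ell$. In the second case they are the lifts of a fixed simple loop in $V_\ell$, based at the other endpoint and going around $b'$. These lifts form a bi-infinite chain through all points of $Q\cap U$.

Property (1) is clear. The edges and the finitely many loops form a locally finite family. So do their lifts, because $G$ is locally a power map in suitable topological coordinates.

Given $a\in Q$, follow a tail from $G(a)$ towards $\infty$ and lift its edges one after another, starting at $a$. If every component $U$ that we meet is proper, we obtain a chain tending to $\infty$. Otherwise we arrive at one of the bi-infinite chains, which is unbounded because $Q$ is discrete and closed.
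\end{proof}

Different segments are allowed to intersect. For $s\in\mathcal S$, let $\alpha_s$ be the boundary of a thin Jordan neighborhood of $s$, contained in the corresponding $G^{-1}(V_\ell)$. Then $i(\gamma,\alpha_s)=2\,i(\gamma,s)$ for simple closed curves $\gamma$.

\subsection{Small flows}
Let $v_t$, $t\in[0,1]$, be a vector field on $\C$, continuous in $(t,z)$ apart from finitely many jumps in $t$, such that $\bar\partial v_t$ and $\rho|v_t|$ are bounded. By \cite{Rei} it generates a unique isotopy $h_t$ of \qc\ maps starting at the identity. We call $h_t$ a \emph{flow} of \emph{length} $\int_0^1\sup\rho|v_t|\,dt$, and we write $h$ both for the flow and for its final map. No point travels farther than the length of the flow. The length gives no bound on the dilatation.

\begin{lmm}[Cut-off]\label{lmm:cutoff}
For each $r\geq r_1$ there are $\delta(r)\in(0,1]$ and a smooth function $\chi:\C\to[0,1]$, equal to $0$ on $D_r$ and to $1$ outside $D_{r+1}$, with the following property. If the flow $h$ of $v_t$ has length at most $\delta(r)$ and $h'$ is the flow of $\chi v_t$, then $h\simeq k\circ h'$ relative to $Q$, where $k$ is $2$-\qc\ and supported in $D_{r+1}$.
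\end{lmm}
\begin{proof}
Take a closed round annulus in $D_{r+1}\setminus D_r$ that avoids $Q$, and let $\chi$ be locally constant off this annulus. Let $\delta(r)$ be small. Then the points of $Q$ beyond the annulus never enter it, so they move in the same way under both flows. The finitely many other points $a\in Q$ are fixed by $h'_t$ and barely moved by $h_t$. Choose an isotopy $k_t$ of $2$-\qc\ maps, starting at the identity and supported in small disjoint disks about these points, with $k_t(a)=h_t(a)$. Then $(k_t\circ h'_t)^{-1}\circ h_t$ fixes $Q$ for all $t$.
\end{proof}

We call $h'$ the \emph{cut-off} of $h$ at radius $r$. Put $\delta=\delta(r_1)/32\pi$.

\begin{defn}[$\mathcal H_n$ and $\mathcal C_n(K)$]
Let $\mathcal H_n$ be the set of flows of length at most $4^{-n}\delta$ that are stationary on $D_{r_1}$, and let
$$\mathcal C_n(K)=\{[h^*\nu]:h\in\mathcal H_n,\ K(\nu)\leq K\}\subset\T(Q).$$
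Equivalently, $\tau\in\mathcal C_n(K)$ if $K_Q([h],\tau)\leq K$ for some $h\in\mathcal H_n$.
\end{defn}

\begin{lmm}[Pull-back of flows]\label{lmm:pullback}
Each $h\in\mathcal H_n$ lifts to a flow $\tilde h$ fixing $0$ and $1$, with $f\circ\tilde h_t=h_t\circ f$. The cut-off $h^\flat$ of $\tilde h$ at radius $r_1$ belongs to $\mathcal H_{n+1}$ and agrees with $\tilde h$ at far points. There is a $2$-\qc\ map $k$ supported in $D^*$ such that, for all $\nu$,
\begin{equation}\label{eqn:pullback}
\sigma[h^*\nu]=[(h^\flat)^*(f\circ k)^*\nu].
\end{equation}
In particular, $\sigma(\mathcal C_n(K))\subset\mathcal C_{n+1}(2K(c)K)$.
\end{lmm}
\begin{proof}
The lift is generated by the field equal to $(v_t\circ f)/f'$ on the tracts and to $0$ elsewhere. By \eqref{eqn:expansion} its length is at most $32\pi\delta=\delta(r_1)\leq1$, and after the cut-off it is at most a quarter of the length of $h$. Now $\sigma[h^*\nu]=[\tilde h^*f^*\nu]$, and Lemma~\ref{lmm:cutoff} gives $\tilde h\simeq k\circ h^\flat$.
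\end{proof}

\section{A priori bounds}\label{sec:bounds}

\subsection{Preliminary constructions}
By the \emph{$\nu$-modulus} of a path family we mean the reciprocal of its extremal length in the structure $\nu$. A structure of dilatation $K$ can multiply moduli by $K$. The next lemma shows that for paths crossing a tract it does much less.

\begin{lmm}[Barriers in a tract]\label{lmm:barrier}
Let $T$ be a tract and $\epsilon>0$. There is $R_0$ such that the following holds for each $R>R_0$ and all sufficiently large $K$. If $K(\nu)\leq K$, then there is an arc $\omega\subset T$ from $\partial D_{R_0}$ to $\C\setminus\overline D_R$ such that the paths in $T$ from $\omega$ to $\partial T$ have $f^*\nu$-modulus at most $\epsilon K$.
\end{lmm}
\begin{proof}
Let $\Phi$ map $(W,\nu)$ conformally onto $\{|w|>1\}$, fixing $\infty$. For $w\in W$ put $x=\log(|w|/r_0)$ and $\xi=\log|\Phi(w)|$. The Gr\"otzsch modulus function $\mu$ satisfies
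$$\log\frac1r\leq\mu(r)\leq\log\frac4r,\qquad\mu(r)\,\mu\Big(\frac{1-r}{1+r}\Big)=\frac{\pi^2}2,$$
and the \qc\ Schwarz lemma gives $K^{-1}\leq\mu(e^{-\xi})/\mu(e^{-x})\leq K$; see \cite[Chapter~II]{LV}. Hence
\begin{equation}\label{eqn:grotzsch}
\xi\leq K(x+\log4),\qquad\log\frac1\xi\leq\mu\Big(\tanh\frac\xi2\Big)\leq\frac{\pi^2K}{2x}.
\end{equation}

Choose $z_*\in T$ so that $x=\pi^3/\epsilon$ at $f(z_*)$, and put $R_0=|z_*|$. Up to a vertical translation, $\zeta=\log\Phi(f(z))$ maps $(T,f^*\nu)$ conformally onto the right half-plane and sends $z_*$ to a point $\xi_*>0$. Let $A=\log4+\log\max_{\overline D_R}|f|$. By the first inequality in \eqref{eqn:grotzsch}, we have $\xi_*\leq KA$, and $\zeta=KA$ corresponds to a point outside $\overline D_R$. Let $\omega$ correspond to $[\xi_*,KA]$.

The metric $|d\zeta|/|\zeta|$ on the half-annulus $\xi_*/e<|\zeta|<eKA$ gives each of our paths length at least $1$. By the second inequality in \eqref{eqn:grotzsch}, its area is
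$$\pi\big(2+\log(KA/\xi_*)\big)\leq\pi\big(2+\log(KA)\big)+\epsilon K/2.$$
This is at most $\epsilon K$ for large $K$.
\end{proof}

\begin{lmm}[Paths leaving an edge]\label{lmm:edge}
Let $\ell$ be an edge and $\epsilon>0$. For every sufficiently large $N$ there is $K_0$ such that the following holds. If $K\geq K_0$ and $\tau\in\mathcal C_0(K)$, then $\sigma^N\tau=[h_N^*\nu_N]$, where $h_N\in\mathcal H_N$, $h_N(\ell)\subset V_\ell$, and the paths from $h_N(\ell)$ to $\partial V_\ell$ have $\nu_N$-modulus at most $\epsilon K$.
\end{lmm}
\begin{proof}
Write $\tau=[h_0^*\nu]$ with $h_0\in\mathcal H_0$ and $K(\nu)\leq K$. Applying \eqref{eqn:pullback} $N$ times gives flows $h_{i+1}=h_i^\flat$ and the structure
$$\nu_N=(f\circ k_1\circ\dots\circ f\circ k_N)^*\nu.$$
Put $\ell'=h_N(\ell)$ and $n=N-1$. The orbit of $\ell$ consists of far points. So $f^i(\ell')=h_{N-i}(f^i(\ell))$ for $0\leq i\leq N$, and this arc is within distance $1$ of $f^i(\ell)$.

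Let $Z$ be a lift of $f^n(\ell')$ under $\exp$, and let $\Omega$ be its $1$-neighborhood for $\tilde\rho$. Pull $\Omega$ back along the orbit of $\ell'$ by logarithmic inverse branches. By \eqref{eqn:expansion} each step divides lengths by at least $4$, so all the images lie over $\C\setminus D^*$, where the $k_i$ are the identity. We obtain a univalent map $\Lambda:\Omega\to\C$ with
$$f^n\circ\Lambda=\exp,\qquad\Lambda(Z)=\ell',\qquad\Lambda^*\nu_N=\exp^*f^*\nu.$$
Its image is within distance $2\cdot4^{-n}$ of $\ell$, and hence lies in $V_\ell$ for large $n$. Let $\Gamma$ be the family of paths in $\Omega$ that start on $Z$ and have $\tilde\rho$-length at least $1/2$. Every path from $\ell'$ to $\partial V_\ell$ begins with the $\Lambda$-image of a member of $\Gamma$. It therefore suffices to estimate the $\exp^*f^*\nu$-modulus of $\Gamma$.

Fix a tract $T$, take $R_0$ from Lemma~\ref{lmm:barrier}, and let $X=\max\{\log R_0,1/\epsilon\}$. Since $\ell$ escapes uniformly, for each large $n$ there is $R$ such that $\Omega$ lies in the strip
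$$\Sigma=\{X<\Re\zeta<\log R\}.$$
These choices do not depend on $h_0$ or $\nu$. For large $K$ take the barrier $\omega$. It contains a cross-cut of the annulus $\exp\Sigma$. The lifts $\omega_m$, $m\in\mathbb Z$, of this cross-cut lie in different components $T_m$ of $\exp^{-1}(T)$. They cut $\Sigma$ into regions of $\tilde\rho$-area at most $2\pi/X$.

The arc $Z$ lies in $\exp^{-1}(f^{-1}(W))$, so it meets at most one of the $T_m$. Number them so that $Z\cap T_m=\emptyset$ for $m\neq0$. Let $U$ be the component of $\Sigma\setminus\bigcup_{m\neq0}\omega_m$ containing $Z$. It has area at most $4\pi/X$, and it is bounded in $\Sigma$ by two of the $\omega_m$ with $m\neq0$.

The members of $\Gamma$ that stay in $U$ have standard modulus at most $16\pi/X$, as the metric $2\tilde\rho$ shows. So their $\exp^*f^*\nu$-modulus is at most $16\pi\epsilon K$. Every other member starts outside $T_m$ and meets $\omega_m$, for one of the two indices above. By Lemma~\ref{lmm:barrier} these members have modulus at most $2\epsilon K$. The total is at most $(16\pi+2)\epsilon K$, and $\epsilon$ was arbitrary.
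\end{proof}

\begin{prp}[Segments become short]\label{prp:short}
For every $s\in\mathcal S$ and $\epsilon>0$ there are $N$ and $K_0$ such that
$$\EL_{\sigma^N\tau}(\alpha_s)\leq\epsilon K\qquad\text{whenever }K\geq K_0\text{ and }\tau\in\mathcal C_0(K).$$
\end{prp}
\begin{proof}
The closed curve $\alpha=G\circ\alpha_s$ lies in $V_\ell\setminus\{b,b'\}$ for an edge $\ell$ with endpoints $b,b'$. Apply Lemma~\ref{lmm:edge}. If $N$ is large, the flow $h_N$ is so short that $V_\ell$ meets $h_N(P\cup Q_0)$ only in $h_N(b)$ and $h_N(b')$, and the homotopy class of $h_N(\alpha)$ in this twice punctured disk has the same topological type as that of $\alpha$.

By Lemma~\ref{lmm:disk}, the extremal length of $\alpha$ in $\C\setminus(P\cup Q_0)$ at $\sigma^N\tau$ is at most $C(1+\epsilon K)$, where $C$ depends only on $s$. The map $G$ is a covering over $\C\setminus(P\cup Q_0)$, and the preimage of this surface lies in $\C\setminus Q$. So Lemma~\ref{lmm:lift} gives the same bound for $\EL_{\sigma^{N+j}\tau}(\alpha_s)$. Since $\epsilon$ was arbitrary, the claim follows.
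\end{proof}

\subsection{Bounds up to a small flow}
Put $\tau_n=\sigma^n[\id]\in\T(Q)$.

\begin{thm}[A priori bound]\label{thm:apriori}
There is $K$ such that $\tau_n\in\mathcal C_0(K)$ for all $n$.
\end{thm}

The idea is to follow $\tau_n$ by points $x_n=[h_n]$ with $h_n\in\mathcal H_0$. Pulling back shortens the flow, which leaves room for a step of definite size towards $\tau_{n+1}$. To return to $\mathcal H_0$ we must then change the structure on a fixed disk. This can undo the step only if a nearly extremal foliation has definite mass on that disk, and the spider will exclude such a foliation.

\begin{proof}
\textbf{(1) The construction.} By \eqref{eqn:field} there is $\eta>0$ such that every normalized $e^\eta$-\qc\ map is the final map of a flow of length at most $\delta/2$. Let $K\geq e^\eta$ and $h_0=\id$. Suppose that $h_n\in\mathcal H_0$ has been defined and that $x_n=[h_n]$ satisfies $K_Q(x_n,\tau_n)\leq K$.

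By \eqref{eqn:pullback} we have $\sigma x_n=[c\circ k\circ h_n^\flat]$, and $K_Q(\sigma x_n,\tau_{n+1})\leq K$. Factoring an extremal map, we find a normalized $e^\eta$-\qc\ map $u$ such that $y_{n+1}=[u\circ c\circ k\circ h_n^\flat]$ satisfies
\begin{equation}\label{eqn:gain}
K_Q(y_{n+1},\tau_{n+1})\leq e^{-\eta}K.
\end{equation}
The concatenated flow $u\circ h_n^\flat$ has length at most $\delta$. Let $h_{n+1}\in\mathcal H_0$ be its cut-off at radius $r_1$, so that $u\circ h_n^\flat\simeq k'\circ h_{n+1}$. Then
\begin{equation}\label{eqn:theta}
y_{n+1}=[\theta\circ h_{n+1}],\qquad\theta=u\circ c\circ k\circ u^{-1}\circ k'.
\end{equation}
The map $\theta$ is $C_1$-\qc, and it is conformal outside a disk $D$, where $C_1$ and $D$ do not depend on $n$ or $K$.

It follows that $K_Q(x_{n+1},\sigma x_n)\leq C_2:=e^\eta C_1$. By induction on $n$ and Lemma~\ref{lmm:pullback},
\begin{equation}\label{eqn:crude}
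K_Q(x_n,\tau_n)\leq C_2^n,\qquad x_n\in\mathcal C_i\big((2K(c)C_2)^i\big)\quad\text{for all }i\geq0.
\end{equation}
Given a finite $E\subset Q$, take $r\geq r_1$ with $E\subset D_r$ and $i$ with $4^{-i}\delta\leq\delta(r)$. By Lemma~\ref{lmm:cutoff}, $K_E([h],[\id])\leq2$ for all $h\in\mathcal H_i$. Hence
\begin{equation}\label{eqn:tame}
K_E(x_n,[\id])\leq C(E),
\end{equation}
with $C(E)$ independent of $n$ and $K$.

If the construction goes on forever for some $K$, we are done. Suppose instead that for every $K$ there is a first $n$ with $K_Q(x_n,\tau_n)>K$. Write $x,y,\tau,h$ for the objects with this index. We let $K\to\infty$ along a sequence and pass to subsequences freely. By \eqref{eqn:crude}, $n\to\infty$. All of $\tau_0,\dots,\tau_{n-1}$ lie in $\mathcal C_0(K)$, so Proposition~\ref{prp:short} gives
\begin{equation}\label{eqn:short}
\EL_\tau(\alpha_s)/K\to0\qquad\text{for each }s\in\mathcal S.
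\end{equation}

\textbf{(2) A nearly extremal curve.} By (T1) and (T2) there are a finite set $E$ with $Q\cap D_K\subset E\subset Q$ and an essential simple closed curve $\gamma\subset\C\setminus E$ such that $\EL_x(\gamma)>K\EL_\tau(\gamma)$. From here on, extremal lengths of $\gamma$ and intersection numbers with $\gamma$ are taken in $\C\setminus E$. Let $q$ be the differential of (T3) for $\gamma$ at $x$. It lives on $\C\setminus h(E)$, and its height is $w=\EL_x(\gamma)^{-1/2}$. Minsky's inequality at $\tau$ gives $w^2i(\gamma,\alpha_s)^2\leq\EL_\tau(\alpha_s)/K$. Thus
\begin{equation}\label{eqn:nocross}
w\,i(\gamma,s)\to0\qquad\text{for each }s\in\mathcal S.
\end{equation}

By \eqref{eqn:gain} we have $\EL_y(\gamma)<e^{-\eta}\EL_x(\gamma)$. On the other hand, the metric $w|q|^{1/2}$ is admissible for the class of $h(\gamma)$. So \eqref{eqn:theta} and the length--area inequality give
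$$\frac1{\EL_y(\gamma)}\leq w^2\Big(1+C_1\int_D|q|\Big).$$
Therefore $\int_D|q|\geq(e^\eta-1)/C_1$.

\textbf{(3) A fixed curve crossed by $\gamma$.} The maps $h$ are normalized, move points by at most $1$, and satisfy \eqref{eqn:tame}. So we may assume that the points $h(a)$, $a\in Q$, converge to distinct points, which form a closed discrete set $Q_\infty$. The poles of $q$ are simple and locally uniformly separated. Hence we may assume that $q$ converges, locally uniformly off $Q_\infty$ and locally in $L^1$, to an integrable meromorphic differential $q_\infty$. By step (2), $q_\infty\neq0$.

Lemma~\ref{lmm:transversal} gives a closed curve $\beta_\infty$ that avoids $Q_\infty$ and the zeros of $q_\infty$ and is transverse to the trajectories of $q_\infty$. For large $K$ it is also transverse to those of $q$. By (T3), the curve $\beta=h^{-1}(\beta_\infty)$ satisfies
\begin{equation}\label{eqn:cross}
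w\,i(\gamma,\beta)\geq c_1>0,
\end{equation}
with $c_1$ independent of $K$.

All the curves $\beta$ lie in a fixed disk $D_R$. Let $E'$ consist of $Q\cap D_R$ and one point $a'\in Q\setminus\overline D_R$. The curve $\beta$ is essential in $\C\setminus E'$, by \eqref{eqn:cross} and because it does not wind around $a'$. The hyperbolic length of $\beta_\infty$ in $\C\setminus h(E')$ is bounded. By \eqref{eqn:tame}, so is the length of the geodesic homotopic to $\beta$ in $\C\setminus E'$. There are finitely many such geodesics. We may therefore assume that the homotopy class of $\beta$ in $D_R\setminus Q$ does not depend on $K$. As $\mathcal S$ is locally finite,
$$C_3:=\sum_{s\in\mathcal S}i(\beta,s)<\infty,$$
where the intersection numbers are taken in $\C\setminus Q$.

\textbf{(4) The contradiction.} Let $R'<R''$, with $R'$ large. Since $q$ has area $1$, some circle $\partial D_r$ with $R'<r<R''$ avoids $h(E)$ and has $|q|^{1/2}$-length at most $(2\pi/\log(R''/R'))^{1/2}$. The curve $\kappa=h^{-1}(\partial D_r)$ surrounds $D_R$ and $a'$, so $\beta$ is not homotopic to a power of $\kappa$. Moreover, $\kappa$ lies in a disk that does not depend on $K$. By Lemma~\ref{lmm:spider} there is a finite family $\mathcal S'\subset\mathcal S$, also independent of $K$, that joins each point of $Q$ in this disk to a point outside it. For large $K$, Lemma~\ref{lmm:count} gives
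$$w\,i(\gamma,\beta)\leq C_3\Big(w\,i(\gamma,\kappa)+\sum_{s\in\mathcal S'}w\,i(\gamma,s)\Big).$$
Let $K\to\infty$. By (T3), \eqref{eqn:nocross} and \eqref{eqn:cross},
$$c_1\leq C_3\big(2\pi/\log(R''/R')\big)^{1/2}.$$
This is false for large $R''$.
\end{proof}

\subsection{Bounds in the \tei\ metric}
The flows $h_n$ may have unbounded dilatation. We now show that this does not affect the orbit.

\begin{thm}[Bounded orbits]\label{thm:bounded}
Every $\sigma$-orbit in $\T(P)$ is bounded.
\end{thm}
\begin{proof}
Since $\sigma$ does not increase distances, it suffices to treat $\tau_n$. By Theorem~\ref{thm:apriori}, $\tau_n=[\varphi_n\circ h_n]$, where $h_n\in\mathcal H_0$, the maps $\varphi_n$ are normalized and uniformly \qc, and $\varphi_0=h_0=\id$. Let $\psi_n$ be the normalized map for which $\varphi_n\circ f\circ\psi_n^{-1}$ is entire. Then
\begin{equation}\label{eqn:step}
\psi_n\circ\tilde h_n\simeq\varphi_{n+1}\circ h_{n+1}\quad\text{relative to }Q.
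\end{equation}

\textbf{(1) A holomorphic motion.} Choose $\lambda_0>1$ so that the maps $\varphi_n^\lambda,\psi_n^\lambda$ with $|\lambda|<\lambda_0$ are uniformly \qc. By \eqref{eqn:field}, their lifts under $\exp$, continued from the identity at $\lambda=0$, move points by at most a constant $M$. Let $X$ be the set of $a\in P$ whose whole orbit has distance more than $3M+1$ from $D^*$. Then $f(X)\subset X$, and $P\setminus X$ is finite.

Define $z_n^\lambda:X\to\C$ by $z_0^\lambda=\id$, by $z_n^0=\id$, and by continuous lifting in $\lambda$ of the equation
$$f\circ(\psi_n^\lambda)^{-1}\circ z_{n+1}^\lambda=(\varphi_n^\lambda)^{-1}\circ z_n^\lambda\circ f.$$
We claim that this is possible, and that $\log z_n^\lambda(a)$ stays within distance $2M$ of $\log a$. Indeed, by induction the logarithm of the right-hand side at $a$ stays within $3M$ of $\log f(a)$. The logarithmic inverse branch reduces this to $3M/4$, and $\psi_n^\lambda$ adds at most $M$. In particular, $z_n^\lambda(X)$ avoids $D^*$.

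Each $z_n^\lambda$ is injective, by induction and uniqueness of lifts. It is also holomorphic in $\lambda$, because the map $\varphi_n^\lambda\circ f\circ(\psi_n^\lambda)^{-1}$ is holomorphic in $(\lambda,z)$ on the images of the tracts. To see this, note that it is continuous, and holomorphic in $z$. Its Taylor coefficients at $\psi_n^\lambda(z)$ are locally uniform limits of divided differences at points $\psi_n^\lambda(z_i)$, and these are holomorphic in $\lambda$. So $z_n^\lambda$ is a holomorphic motion of $X$.

\textbf{(2) Its braid.} Say that two motions of $X$ in $\C^*=\C\setminus\{0\}$, parametrized by $t\in[0,1]$, \emph{have the same braid} if their restrictions to each finite set are homotopic, with fixed ends, through motions in $\C^*$. Two normalized isotopies starting at the identity, whose final maps are isotopic relative to $P$, have the same braid. This holds because $\T(E\cup\{0,1\})$ is simply connected for finite $E$.

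We claim that $z_n^t$ and $\varphi_n^t\circ h_{n,t}$ have the same braid. This is clear for $n=0$; assume it for $n$. Then $(\varphi_n^t)^{-1}\circ z_n^t$ and $h_{n,t}$ are motions in $W$ with the same braid. The inclusion $W\subset\C^*$ is isotopic to a homeomorphism, so the homotopies can be taken in $W$. Lifting them to $f^{-1}(W)\subset\C^*$ shows that $(\psi_n^t)^{-1}\circ z_{n+1}^t$ and $\tilde h_{n,t}$ have the same braid. Apply $\psi_n^t$ and use \eqref{eqn:step} to obtain the claim for $n+1$.

\textbf{(3) The remaining points.} Choose $r\geq r_1$ with $P\setminus X\subset D_r$. By Theorem~\ref{thm:apriori} and Lemmas~\ref{lmm:pullback} and~\ref{lmm:cutoff}, there is $K'$ such that each $\tau_n$ can also be written as $[\varphi\circ h]$, where $\varphi$ is normalized and $K'$-\qc\ and the flow $h$ is stationary on $D_r$. By step (2), $z_n^t$ and $\varphi^t\circ h_t$ have the same braid.

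After decreasing $\lambda_0>1$, there is a closed disk $\Delta$ about $0$, independent of $n$, that avoids $z_n^\lambda(X)$ and $\varphi^\lambda(\C\setminus D_1)$ for $|\lambda|<\lambda_0$. Extend these two motions by the identity on $\Delta$. By S{\l}odkowski's theorem \cite{Sl} they extend further to holomorphic motions $A^\lambda$ and $B^\lambda$ of $\C$. Put $\Theta_t=(B^t)^{-1}\circ A^t$. The dilatation of $\Theta_1$ is bounded in terms of $\lambda_0$.

The isotopies $\Theta_t$ and $h_t$ are stationary on $\Delta$. They have the same braid in $\C^*$, and hence in $\C\setminus\Delta$. By isotopy extension, $\Theta_1\simeq h$ relative to $\Delta\cup E$ for every finite $E\subset X$.

Finally, fix a \qc\ map $\Xi$, supported in $D_r$, that fixes $X$ and maps $P\setminus X$ into $\Delta$. It commutes with $h$. So $h\simeq\Xi^{-1}\circ\Theta_1\circ\Xi$ relative to $(P\setminus X)\cup E$. By (T1), $K_P([\id],\tau_n)\leq K'K(\Xi)^2K(\Theta_1)$.
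\end{proof}

\section{Contraction and the fixed point}\label{sec:contraction}

\subsection{Contraction on finite sets}

\begin{prp}[Contraction]\label{prp:contraction}
For all $\tau,\tau'\in\T(P)$ and every finite $E\subset P$, we have $K_E(\sigma^n\tau,\sigma^n\tau')\to1$.
\end{prp}
\begin{proof}
Assume that $0,1\in E$. Join $\tau$ to $\tau'$ by a straight path of Beltrami coefficients. By Theorem~\ref{thm:bounded}, all forward images of this path lie in a bounded set. For a point of the path, choose normalized, uniformly \qc\ representatives $\varphi_i$ of its iterates. Put $P_i=\varphi_i(P)$, and let $g_i=\varphi_{i-1}\circ f\circ\psi_{i-1}^{-1}$ be entire with $\psi_{i-1}$ normalized. Then $g_i(P_i)\cup\SV(g_i)\subset P_{i-1}$. The sets $P_i$ are locally uniformly separated, and the $g_i$ lie in a compact family of transcendental entire functions. All constants below are uniform along the path.

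Let $q_n$ be a rational quadratic differential of $L^1$-norm $1$ whose finite poles lie in $\varphi_n(E)$, and put $q_{i-1}=(g_i)_*q_i$. Each $q_i$ is rational and integrable, its finite poles lie in $P_i$, and $\|q_{i-1}\|\leq\|q_i\|$. The coderivative of $\sigma^n$ followed by the projection to $\T(E)$ sends $q_n$ to $q_0$, as in \cite{DH}. So it suffices to show that $\|q_0\|\to0$ uniformly as $n\to\infty$.

\textbf{(1) Residues.} Put $\Sigma_i=\sum_p|\operatorname{Res}_pq_i|/\rho(p)$, the sum being over the finite poles. We have
$$q_i=\sum_{p\neq0,1}(\operatorname{Res}_pq_i)\,\frac{p(p-1)\,dz^2}{z(z-1)(z-p)},$$
and the last fraction has norm at most $C/\rho(p)$. So $\|q_i\|\leq C\Sigma_i$. Also $\Sigma_n\leq C(E)$.

Choose $R$ so that $\log R\geq64\pi$, all $\SV(g_i)$ lie in $D_R$, and \eqref{eqn:expansion} holds for every $g_i$ wherever $|g_i|\geq R$. Put $m_i=\int_{D_{2R}}|q_i|\leq1$. The poles in $D_R$ contribute at most $Cm_i$ to $\Sigma_i$, because they are simple and separated. The residue of $q_{i-1}$ at a point $p'\notin D_R$ is $\sum_{g_i(p)=p'}\operatorname{Res}_pq_i/g_i'(p)$. By \eqref{eqn:expansion},
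\begin{equation}\label{eqn:residues}
\Sigma_{i-1}\leq\tfrac12\Sigma_i+C(m_i+m_{i-1}).
\end{equation}
In particular, the $\Sigma_i$ are uniformly bounded.

\textbf{(2) Loss of mass.} For each $\epsilon>0$ there is $\epsilon'>0$ such that $m_i\geq\epsilon$ implies $\|q_{i-1}\|\leq\|q_i\|-\epsilon'$. Suppose not. Then there is a sequence of pairs $(q_i,g_i)$, with loss tending to $0$, that converges to a pair $(q,g)$. Here $q\neq0$ is integrable and meromorphic, $g$ is transcendental, and $g_*q$ is meromorphic.

Let $\iota,\iota'$ be two inverse branches of $g$ on a small disk avoiding the limit of the sets $P_{i-1}$. Since the loss tends to $0$, we have $|\iota^*q+\iota'^*q|=|\iota^*q|+|\iota'^*q|$. So all the differentials $\iota^*q$ are positive multiples of each other. The meromorphic function $g^*g_*q/q$ is then positive on an open set, hence constant. It follows that all the $\iota^*q$ are equal. There are infinitely many of them, which contradicts the integrability of $q$.

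\textbf{(3) Conclusion.} By step (2), at most $1/\epsilon'$ of the indices $1\leq i\leq n$ have $m_i\geq\epsilon$. So for large $n$ there is an arbitrarily long run of consecutive indices with $m_i<\epsilon$. At the lower end of this run, \eqref{eqn:residues} gives $\Sigma_i\leq(4C+1)\epsilon$. Hence $\|q_0\|\leq\|q_i\|\leq C(4C+1)\epsilon$.
\end{proof}

\subsection{Proof of Classification Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:bounded}, the points $\tau_n\in\T(P)$ have normalized, uniformly \qc\ representatives $\varphi_n$. Let $\psi_n$ be normalized with $\varphi_n\circ f\circ\psi_n^{-1}$ entire; it represents $\tau_{n+1}$. Along a subsequence, $\varphi_n\to\varphi$ and $\psi_n\to\psi$, where $\varphi,\psi$ are \qc\ and $g=\varphi\circ f\circ\psi^{-1}$ is entire.

Proposition~\ref{prp:contraction}, applied to $\tau_0$ and $\tau_1$, gives $K_E([\varphi],[\psi])=1$ for every finite $E\subset P$. By (T1), $\varphi\simeq\psi$ relative to $P$. So $[\varphi]$ is a fixed point of $\sigma$, and $f$ is Thurston equivalent to $g$.

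The same proposition shows that every orbit converges to $[\varphi]$ in each $\T(E)$. By (T1) there is no other fixed point. A fixed point determines the entire function up to affine conjugation, by isotopy lifting.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Nd}]
We return to the coordinates in which $f=c\circ f_0$. Corollary~\ref{cor:order} gives $\varphi\circ f=g\circ\psi$. The function $g$ is a polynomial of degree $d$ in some $e^{\alpha z}$ (see the proof of \cite[Theorem~4.5]{Bo2}). After an affine conjugation, $g\in\mathcal N_d$.

Let $\varphi_t$, $t\in[0,1]$, be the geodesic homotopy from $\varphi$ to $\psi$ in $\C\setminus\varphi(P)$, constant on $P$. Its tracks have bounded hyperbolic length \cite{EM}, and hence bounded $\rho$-length. Extend it to $t\geq0$ by lifting, so that $g\circ\varphi_{t+1}=\varphi_t\circ f$. Let $J$ be the set of points whose $f$-orbits avoid a large disk. By \eqref{eqn:expansion} for $g$, the tracks of points of $J$ over $[n,n+1]$ have length $O(2^{-n})$. So $\varphi_t$ converges on $J$ to a continuous map $\vartheta$ with $g\circ\vartheta=\vartheta\circ f$, and $\vartheta=\varphi$ on $P\cap J$.

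On a right half-plane $H$, choose branches of $\log f$ and $\log g$ of the form $dz+o(1)$ as $\Re z\to\infty$. Take a half-plane $H'\subset H$ with $\psi(H')\subset H$. We may assume that $J\subset H'$ and $\varphi_t(J)\subset H$ for $t\geq1$. Choose a lift $\Phi_0$ of $\varphi$ under $\exp$, near $\infty$, such that $\log g\circ\psi=\Phi_0\circ\log f$ on $H'$. Let $\Phi_t$ be the lifted homotopy, with limit $\Phi_\infty$ over $J$. For $z\in J$ and $\zeta=\log f(z)$ we get
\begin{equation}\label{eqn:asymptotics}
d\,(\vartheta(z)-z)=\Phi_\infty(\zeta)-\zeta+o(1).
\end{equation}
The map $\Phi_\infty$ has bounded $\tilde\rho$-displacement. So $z$ and $\vartheta(z)$ are at bounded hyperbolic distance in the right half-plane, and $\Log\vartheta(z)-\Log z$ is bounded on $J$, where $\Log$ is the principal branch.

Since $H'$ is connected, there is $m\in\mathbb Z$ with $\Phi_1\circ\Log=\Log\psi+2\pi im$ on $H'$. The later tracks stay in $H$, so $\Phi_\infty\circ\Log=\Log\vartheta+2\pi im$ on $J$. The right-hand side of \eqref{eqn:asymptotics} therefore equals
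$$\Log\vartheta(f(z))-\Log f(z)+2\pi im+o(1).$$
This shows first that $\vartheta(z)-z$ is bounded on $J$, and then that it tends to $2\pi im/d$ as $\Re z\to\infty$. Conjugation by this translation preserves $\mathcal N_d$, so we may assume that $\vartheta(z)-z\to0$. This is the first assertion. It implies that two escaping points with the same image under $\vartheta$ have asymptotic orbits, which merge by expansion.

Let $\mathcal R$ be a ray tail through $a\in P$, let $f^n(\mathcal R)\subset J$, and let $z\in\mathcal R$. If $\vartheta(f^n(z))\notin\varphi(P)$, then $g^n$ is a covering over a neighborhood of this point, so $\varphi_t$ converges uniformly on $\mathcal R$ near $z$. Otherwise the orbit of $z$ merges with an orbit in $P$, and after increasing $n$ we have $f^n(z)\in P$. For $z'\in\mathcal R$ near $z$, the whole track of $f^n(z')$ then stays near $\varphi(f^n(z))$. Hence $\varphi_t(z')$ stays near $\varphi_n(z)$ for all $t\geq n$.

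Thus $\vartheta=\lim\varphi_t$ exists and is continuous along $\mathcal R$, and $\vartheta(a)=\varphi(a)$. Orbits of distinct points of $\mathcal R$ do not merge, so all the curves $g^i\circ\vartheta\circ\mathcal R$ are injective. They escape uniformly and are asymptotic to $f^i\circ\mathcal R$. So $\vartheta\circ\mathcal R$ is a ray tail of $g$ with the same external address.
\end{proof}

\appendix
\section{Curves and extremal length}\label{sec:app}

\begin{lmm}[Twice punctured disks]\label{lmm:disk}
Let $V$ be a Jordan domain with a conformal structure, let $\ell\subset V$ be an arc with endpoints $b,b'$, and let $\alpha$ be a closed curve in $V\setminus\{b,b'\}$. If the paths from $\ell$ to $\partial V$ have modulus at most $M$, then $\alpha$ has extremal length at most $C(1+M)$ in $V\setminus\{b,b'\}$. Here $C$ depends only on the topological type of $(V,b,b',[\alpha])$.
\end{lmm}
\begin{proof}
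Map $V$ conformally onto the strip $\{|y|<\pi/2\}$ so that $b,b'$ go to the real points $\pm L/2$. The vertical segments from $\ell$ to the upper side show that $L\leq\pi M$. If $L\geq1$, a horizontal compression maps the punctured strip $L$-quasiconformally onto the one with $L=1$. If $L<1$, the latter embeds in ours by scaling. The class of $\alpha$ in the strip with $L=1$ is determined by the topological type, since an orientation-preserving homeomorphism of an open disk fixing two points is isotopic to the identity relative to them. This class has finite extremal length, as the small translates of a smooth representative show.
\end{proof}

\begin{lmm}[Lifting]\label{lmm:lift}
If $G:Y'\to Y$ is a holomorphic covering and $\alpha$ is a closed curve in $Y'$, then $\EL(\alpha)\leq\EL(G\circ\alpha)$.
\end{lmm}
\begin{proof}
Given a conformal metric on $Y'$, push its area form forward to $Y$. This gives a metric of the same area for which $G$ does not decrease lengths. Every curve homotopic to $G\circ\alpha$ lifts to a curve homotopic to $\alpha$.
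\end{proof}

\begin{lmm}[Closed transversals]\label{lmm:transversal}
Let $q\neq0$ be an integrable meromorphic quadratic differential on $\C$, and let $Y$ be a closed discrete set containing its zeros and poles. Then some smooth closed curve in $\C\setminus Y$ is transverse to the trajectories of $q$.
\end{lmm}
\begin{proof}
We use the recurrence of trajectories, as in \cite{St}. Consider unit speed motion along the orthogonal trajectories, on the space of pairs consisting of a point and one of its two directions. It preserves the finite measure $|q|$. Only countably many trajectories run into $Y$. The pairs that reach $\partial D_r$ within time $t$ have measure at most $2t\int_{\partial D_r}|q|^{1/2}$. By integrability, this tends to $0$ along a sequence $r\to\infty$. So the motion is defined for all times almost everywhere.

By Poincar\'e recurrence, some orbit returns arbitrarily close to its starting point with the same direction. Close it up by a transverse arc in a small flow box.
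\end{proof}

\begin{lmm}[Counting crossings]\label{lmm:count}
Let $E\subset\C$ be finite, and let $\gamma,\kappa$ be essential simple closed curves in $\C\setminus E$. Let $\beta$ be an essential closed curve inside $\kappa$, not homotopic to a power of $\kappa$. Let $\mathcal S'$ be a finite family of arcs in $\C\setminus E$, each joining two distinct points of $E$, such that every point of $E$ inside $\kappa$ is joined by a chain of these arcs to a point outside $\kappa$. Then
$$i(\gamma,\beta)\leq\Big(\sum_{s\in\mathcal S'}i(\beta,s)\Big)\Big(i(\gamma,\kappa)+\sum_{s\in\mathcal S'}i(\gamma,s)\Big).$$
\end{lmm}
\begin{proof}
Assume that $i(\gamma,\beta)>0$. Replace all curves and arcs by hyperbolic geodesics, which realize the intersection numbers. Then $\beta$ still lies strictly inside $\kappa$. Move the arcs slightly off $\gamma\cap\beta$, without changing their numbers of crossings.

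Let $Y$ be the union of the arcs, the set $E$, and the closed exterior of $\kappa$ in the sphere. It is closed and connected, so its complementary components are simply connected. In particular, none of them contains $\beta$ or $\gamma$. Thus the two factors on the right bound the numbers of pieces of $\beta\setminus Y$ and of $\gamma\setminus Y$. A piece of $\beta$ and a piece of $\gamma$ in the same component cross at most once, because the component lifts to the hyperbolic plane.
\end{proof}

\end{document}
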